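\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\io}{\iota}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Non-uniqueness for 2-D MHD system]{Non-uniqueness of Leray--Hopf solutions of 2-D incompressible MHD system without resistivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the 2-D incompressible magneto-hydrodynamical system on the torus, with viscosity, without resistivity and without external force. For every $p<3$ we find initial data, arbitrarily close to a uniform magnetic field, that launch uncountably many global Leray--Hopf solutions with $\na u,B\in C([0,\infty);L^p)$. These solutions lose energy much faster than viscosity accounts for, although their field lines are carried by a flow of homeomorphisms. The exponent $3$ is optimal for this loss, since the energy equality holds when $\na u,B\in L^3$. The proof is a convex integration of the flow map in Lagrangian coordinates. Thin shear layers amplify the frozen-in field, whose Maxwell stress then cancels the error in the momentum equation.
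\end{abstract}
\maketitle

\noindent{\sl Keywords:} Non-resistive MHD system, Leray--Hopf solutions, anomalous dissipation, convex integration, Lagrangian coordinates

\smallskip
\noindent{\sl AMS Subject Classification (2020):} 35Q35, 76W05, 35A02, 35D30

\section{Introduction}

This paper concerns the finite energy solutions of the system
\begin{equation}\label{1.1}
\left\{\begin{aligned}
&\p_t\phi+u\cdot\na\phi=0,\qquad (t,x)\in\R^+\times\T^2,\\
&\p_tu+u\cdot\na u-\Delta u+\na P=-\dv(\na\phi\otimes\na\phi),\\
&\dv u=0,
\end{aligned}\right.
\end{equation}
where $\T^2=\R^2/\mathbb Z^2$. The unknowns are the velocity $u$, the pressure $P$ and the magnetic potential $\phi$, whose gradient is periodic. In terms of the field $B=(\p_2\phi,-\p_1\phi)$ and the total pressure $\Pi$, we have
\begin{equation}\label{1.2}
\left\{\begin{aligned}
&\p_tB+u\cdot\na B=B\cdot\na u,\\
&\p_tu+u\cdot\na u-\Delta u+\na\Pi=B\cdot\na B,\\
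&\dv u=\dv B=0.
\end{aligned}\right.
\end{equation}
The equilibrium $\phi=x_2$, $u=0$ corresponds to the uniform field $e_1=(1,0)$. Smooth solutions obey the energy equality
\begin{equation}\label{1.3}
E(t)+\int_s^t\|\na u\|_{L^2}^2\,dt'=E(s),\qquad E=\frac12\bigl(\|u\|_{L^2}^2+\|B\|_{L^2}^2\bigr).
\end{equation}

If $B=0$, or if a resistive term $\Delta B$ is added to the first equation of \eqref{1.2}, the two-dimensional theory is complete. Solutions in the energy class are unique, satisfy \eqref{1.3} and are smooth for $t>0$; see \cite{DL,ST}. Without resistivity, Lin, Xu and Zhang \cite{LXZ} proved on $\R^2$ that small, smooth, admissible perturbations of the uniform field generate unique global solutions. Their theorem has been refined many times, beginning with \cite{RWXZ}; a recent account is in the introduction of \cite{WYZZ}. For large data there is local wellposedness in $H^s$, $s>1$ \cite{FMRR}, while norm inflation occurs in several borderline spaces \cite{CNY,BGG}. These results leave two basic questions about the energy class unanswered. Does the two-dimensional uniqueness theorem survive when the resistivity is removed? And is viscosity then the only way to lose energy? The second question is related to the conjecture, recalled in \cite{LXZ} from \cite{ChCa}, that a plasma can dissipate energy at a rate independent of its resistivity. We shall answer both questions in the negative, arbitrarily close to the uniform field.

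Non-unique weak solutions are known for the ideal MHD system in three dimensions \cite{BBV,FLS,EPP,GS} and for the viscous and resistive one \cite{LZZ,Dai}. The viscous examples lie outside the Leray--Hopf class. In particular, convex integration for viscous fluids, which began with \cite{BV}, has not produced non-uniqueness in that class for the Navier--Stokes equations. The results which do reach it rely on an unstable self-similar flow in three dimensions, either with an external force \cite{ABC} or with a computer-assisted analysis \cite{HWY}. To our knowledge, no non-uniqueness result for Leray--Hopf solutions of the unforced planar system \eqref{1.2} was available.

We use the standard notion of solution.

\begin{defi}\label{def1}
A weak solution of \eqref{1.2} is a pair with $u\in L^\infty_tL^2_x\cap L^2_tH^1_x$ and $B\in L^\infty_tL^2_x$ on bounded time intervals, weakly continuous in $L^2$, which solves \eqref{1.2} in the sense of distributions, all products being written in divergence form. It is a Leray--Hopf solution if \eqref{1.3} holds with $\leq$ in place of $=$, for $s=0$ and almost every $s>0$, and for all $t\geq s$.
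\end{defi}

Our main result is the following.

\begin{thm}\label{th1}
Let $2<p<3$ and $0<\delta<1$. There are divergence free $u_0,B_0$ with
\[
\|u_0\|_{W^{1,p}}+\|B_0-e_1\|_{L^p}\leq\delta
\]
for which \eqref{1.2} has uncountably many Leray--Hopf solutions on $[0,\infty)$. Each of them has the following properties.
\begin{enumerate}
\item[(i)] $u\in C([0,\infty);W^{1,p}(\T^2))$ and $B\in C([0,\infty);L^p(\T^2))$.
\item[(ii)] The energy is a smooth function of time, and for every $t\geq0$,
\begin{equation}\label{1.4}
E'(t)<0,\qquad \|\na u(t)\|_{L^2}^2\leq\delta\,|E'(t)|.
\end{equation}
\item[(iii)] There is a continuous family of area preserving homeomorphisms $X(t,\cdot)$ with $\p_tX=u(t,X)$ such that $\phi(t,X(t,y))=y_2$.
\end{enumerate}
\end{thm}

Thus the energy inequality holds strictly between any two times, and viscosity is responsible for at most the fraction $\delta$ of the loss. By (iii), the remaining loss takes place without any reconnection of field lines.

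The same construction shows that, at this regularity, the momentum equation puts almost no restriction on the motion of the fluid.

\begin{thm}\label{th2}
Let $2<p<3$. Let $\bar u,\bar B$ be smooth divergence free fields on $[0,T]\times\T^2$ which solve the first equation of \eqref{1.2}. Assume that $\bar u$ has zero mean and that $\bar B$ has no zeros, and let $\bar E$ be their energy. Then there is $C_*\geq0$ with the following property. For every smooth function $e>\bar E+C_*$ on $[0,T]$ and every $\eta>0$, the system \eqref{1.2} has a weak solution with
\[
\na u,\,B\in C([0,T];L^p),\qquad E(t)=e(t),\qquad \|u-\bar u\|_{L^\infty}\leq\eta .
\]
If $(\bar u,\bar B)$ solves all of \eqref{1.2}, one can take $C_*=0$.
\end{thm}

The range $p<3$ cannot be enlarged in either theorem.

\begin{thm}\label{th3}
A weak solution of \eqref{1.2} with $\na u,B\in L^3((0,T)\times\T^2)$ satisfies \eqref{1.3} for almost all $0<s<t<T$.
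\end{thm}

\begin{rmk}
Theorem \ref{th3} is a direct application of the commutator lemma of DiPerna and Lions \cite{DPL}. The new content is in Theorems \ref{th1} and \ref{th2}. Together, the three results identify $p=3$ as the Onsager exponent of \eqref{1.2} in the scale $\na u,B\in L^p$. Adding a dummy variable gives the solutions of Theorems \ref{th1} and \ref{th2} on $\T^3$ as well.
\end{rmk}

\begin{rmk}
The data in Theorem \ref{th1} are not smooth, and by weak--strong uniqueness they cannot be. The question raised in \cite{LXZ}, whether smooth solutions can become singular, is not settled here. Nor do we decide whether uniqueness holds at $p=3$, or whether our solutions are limits of resistive ones.
\end{rmk}

\begin{rmk}
Several ingredients are borrowed. Relaxed solutions with a positive stress and a prescribed energy come from De Lellis and Sz\'ekelyhidi \cite{DS1,DS2}, and the splitting of the stress into rank one pieces goes back to Nash \cite{Na}. Keeping the induction equation exact by perturbing with volume preserving maps is an idea used for ideal MHD in \cite{EPP,GS}. We concentrate the perturbation on small sets as in \cite{AFS,MS,BV}, use time cutoffs and mollification along the flow as in \cite{Is}, and let the time scale depend on the point as in \cite{BMNV}. The feature specific to \eqref{1.2} is that the error is cancelled by the frozen-in field. The velocity only has to amplify that field. Its perturbation tends to zero uniformly as the spatial frequency grows, while its gradient stays bounded. This is why the Leray--Hopf class is within reach.
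\end{rmk}

\noindent{\bf Notations.} We write $(\na u)_{ij}=\p_ju_i$, $(a\otimes b)_{ij}=a_ib_j$, $(\dv G)_i=\p_jG_{ij}$ and $N^\perp=(-N_2,N_1)$. Matrices carry the operator norm. If $G$ is $1$-periodic in a variable $\theta$, then $\langle G\rangle$ is its mean in $\theta$. The exponent $p\in(2,3)$ is fixed throughout. We write $a\lesssim b$ if $a\leq Cb$ with $C$ depending only on $p$, and $a\sim b$ if also $b\lesssim a$. For a vector field $f$ with zero mean we set
\[
\mathcal Rf=\Delta^{-1}\bigl(\na f+\na f^T-(\dv f)I\bigr).
\]
This matrix is symmetric and trace free, and $\dv\mathcal Rf=f$.

\section{Lagrangian formulation of the system \eqref{1.2}}\label{sect2}

Fix a smooth divergence free field $b_0$ on $\T^2$ without zeros. Let $X(t,y)$, $t\geq0$, be a smooth family of area preserving diffeomorphisms of $\T^2$, and put
\begin{equation}\label{2.1}
F=\na_yX,\qquad b=Fb_0,\qquad L=(\p_tF)F^{-1}.
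\end{equation}
Define $u$ and $B$ by $u\circ X=\p_tX$ and $B\circ X=b$. Then $(\na u)\circ X=L$, both fields are divergence free, and the first equation of \eqref{1.2} holds identically. By Piola's identity, $(\dv_xG)\circ X=\dv_y((G\circ X)F^{-T})$. Hence the momentum equation is the case $S=0$ of the equation below.

\begin{defi}\label{def2}
A relaxed solution is a pair $(X,S)$, with $S(t,y)$ a smooth symmetric matrix, such that for some smooth function $q$,
\begin{equation}\label{2.2}
\p_t^2X=\dv_y(\Sigma F^{-T}),\qquad \Sigma=L+L^T+b\otimes b+S-qI.
\end{equation}
Its energy is
\[
\mathcal E(t)=\frac12\int_{\T^2}\bigl(|\p_tX|^2+|b|^2+\tr S\bigr)\,dy.
\]
\end{defi}

In Eulerian terms, \eqref{2.2} is the momentum equation with the additional force $\dv(S\circ X^{-1})$. From now on $\p_t$ is taken at fixed $y$. The size of $S$ is measured by
\[
r=\frac12\tr S,\qquad m=\frac r{|b|^2}.
\]
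We fix the exponents
\begin{equation}\label{2.3}
\ell=\frac3{3-p}>3,\qquad \e=\frac1{12\ell},\qquad k\in\mathbb N\ \text{ with }\ k\geq8+12\ell,
\end{equation}
and we associate with a number $K>1$ the parameters
\begin{equation}\label{2.4}
\ga=K^\ell,\qquad \Ga=K^\e .
\end{equation}
Let $c_0$ be the absolute constant of Lemma \ref{lem1} below.

\begin{defi}\label{def3}
Let $(X,S)$ be a relaxed solution and $\La(t,y)$ a smooth positive function. The triple $(X,S,\La)$ is $K$-admissible if, on $[0,\infty)\times\T^2$,
\begin{gather}
r>0,\qquad |S-rI|\leq c_0r,\label{2.5}\\
|\p_t\La|\leq\La^2,\qquad |\p_t^jL|\leq\La^{j+1}\ \ (0\leq j\leq k),\qquad |\p_t^jS|\leq\La^jr\ \ (1\leq j\leq k),\label{2.6}\\
\La\leq K|b|^2,\qquad K^{-k}\leq m\leq K\ga .\label{2.7}
\end{gather}
We write $\lambda(t)=\min_y\La(t,y)$.
\end{defi}

The function $\La$ is a local frequency in time. By \eqref{2.6}, both $1/\La$ and $1/\lambda$ are $1$-Lipschitz in $t$. No bound on derivatives in $y$ is imposed. Theorems \ref{th1} and \ref{th2} will follow from the next statement.

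\begin{thm}\label{T}
There is $K_*=K_*(p)$ such that the following holds. Let $K\geq K_*$ and $\eta>0$, and let $(X,S,\La)$ be $K$-admissible, with Eulerian fields $(\bar u,\bar B)$. Then \eqref{1.2} has a weak solution $(u,B)$ with $\na u,B\in C([0,\infty);L^p)$, $E(t)=\mathcal E(t)$ and $\|u-\bar u\|_{L^\infty}\leq\eta$. For $s\in\{2,p\}$ and all $t\geq0$,
\begin{equation}\label{2.8}
\begin{aligned}
\|\na u(t)-\na\bar u(t)\|_{L^s}^s&\lesssim\ga^2\int_{\T^2}m\La^s\,dy,\\
\|B(t)-\bar B(t)\|_{L^s}^s&\lesssim\ga^2\int_{\T^2}m|b|^s\,dy .
\end{aligned}
\end{equation}
There is a continuous family of area preserving homeomorphisms $X_\infty$ with $\p_tX_\infty=u(t,X_\infty)$. If $\phi_0$ is a potential of $b_0$, then $\phi_0\circ X_\infty^{-1}$ is a potential of $B$.

Finally, if the members of a family of $K$-admissible triples coincide on $[0,t_*]$, the solutions can be chosen to coincide on $[0,t_*-1/(2\lambda(t_*))]$.
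\end{thm}

\noindent{\bf Scheme of the proofs.}
We remove $S$ by an iteration which keeps $\mathcal E$ fixed. In one step, $X$ is composed with shears supported on thin disjoint strips in the variable $y$. The shears amplify $b$ by the factor $\ga$, and the mean of the new Maxwell stress replaces $S$. Up to much smaller terms, the new error lives on the strips, where the field is now strong. Since the strips can be made as fine as we please, only derivatives in time have to be tracked.

Section \ref{sect3} explains the exponent $3$ and describes the effect of one shear. Section \ref{sect4} carries out a full step. Theorem \ref{T} is proved in Section \ref{sect5}, and Theorems \ref{th1} and \ref{th2} in Section \ref{sect6}. The appendices contain the computation for one shear and the proof of Theorem \ref{th3}.

\section{Preliminary}\label{sect3}

\subsection{Heuristic analysis of the iteration}
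This subsection is not used in the proofs. A shear of size $\sigma$ along a unit vector $\tau$, with normal $n$ not orthogonal to $b$, changes $b$ into $b+\sigma(b\cdot n)\tau$. Suppose that $|\sigma|\sim\ga$ on strips which fill a fraction $f$ of a small region. The mean of $b\otimes b$ then gains about $f\ga^2|b|^2\,\tau\otimes\tau$. This matches a rank one piece of $S$ if $f=m/\ga^2$.

The price is the tangential traction $\p_t\sigma+\sigma(b\cdot n)^2$ on the strips. It has size $\ga|b|^2$ when $\La\lesssim|b|^2$, whereas the new field has size $\ga|b|$. So the new value of $m$ is about $1/\ga$, and the next generation of strips fills the fraction $\ga^{-3}$ of the present one. The field and the strain rate both grow by the factor $\ga$ in each generation. The integrals of their $s$-th powers are therefore multiplied by $\ga^{s-3}$.

\subsection{Rank one decomposition and cutoff functions}

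\begin{lem}\label{lem1}
There is an absolute constant $c_0\in(0,1/200)$ with the following property. Let $\tau_1^0,\tau_2^0,\tau_3^0$ be unit vectors making the angles $\pi/6$, $\pi/2$, $5\pi/6$ with a given direction. If $G$ is symmetric, $|G-I|\leq10c_0$, and $\tau_j$ are unit vectors with $|\tau_j-\tau_j^0|\leq10c_0$, then
\[
G=\sum_{j=1}^3a_j^2\,\tau_j\otimes\tau_j,\qquad \frac12\leq a_j\leq1 .
\]
The $a_j$ are smooth functions of $(G,\tau_1,\tau_2,\tau_3)$, and their derivatives of each order are bounded by absolute constants.
\end{lem}

\begin{proof}
The matrices $\tau_j^0\otimes\tau_j^0$ form a basis of the symmetric matrices, and $I=\frac23\sum_j\tau_j^0\otimes\tau_j^0$. The claim follows from Cramer's rule.
\end{proof}

Fix $\e_1=\e_1(p)\in(0,1)$ so small that, for all $K>1$,
\begin{equation}\label{3.1}
\bigl(\ga\,\Ga^{k+1}K^{k+1}\bigr)^{\e_1}\leq\Ga^{1/2}.
\end{equation}
Given $\La$, we call a smooth function $w$ with values in $[0,1]$ \emph{flat} if
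\begin{equation}\label{3.2}
|\p_t^jw|\lesssim\La^jw^{1-\e_1},\qquad 1\leq j\leq k+1 .
\end{equation}
Products of flat functions are flat, provided that a bounded number of factors differ from $1$ near each point. If $w$ is flat and $z\in[0,1]$ is independent of time, then $zw$ is flat. If $1-w$ is flat, so is $1-zw$, because $1-zw\geq z(1-w)$.

Let $\vartheta(s)=e^{-1/s}/(e^{-1/s}+e^{-1/(1-s)})$ on $(0,1)$, extended by $0$ to the left and by $1$ to the right. It satisfies
\[
|\vartheta^{(j)}|\lesssim\min(\vartheta,1-\vartheta)^{1-\e_1},\qquad 1\leq j\leq k+1.
\]
All our time cutoffs are built from $\vartheta$. In particular, an increasing sequence $t_0<t_1<\cdots$ carries a partition $\sum_l\chi_l^2=1$, defined on $[t_l,t_{l+1}]$ by
\begin{equation}\label{3.3}
\chi_l=\cos\Bigl(\frac\pi2\vartheta(s)\Bigr),\qquad \chi_{l+1}=\sin\Bigl(\frac\pi2\vartheta(s)\Bigr),\qquad s=\frac{t-t_l}{t_{l+1}-t_l}.
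\end{equation}
The other $\chi$'s vanish on that interval, and $\chi_0=1$ for $t\leq t_0$. These functions are flat wherever $t_{l+1}-t_l\gtrsim1/\La$.

\subsection{A single shear}
Let $(X,S)$ be a relaxed solution, $U\subset\T^2$ a small disc and $N\in\R^2\setminus\{0\}$. The phase $N\cdot y$ is well defined on $U$. Since $\det F=1$, the vectors $FN^\perp$ and $F^{-T}N$ are orthogonal and have the same length. We put
\begin{equation}\label{3.4}
\kappa=|FN^\perp|,\qquad \tau=\kappa^{-1}FN^\perp,\qquad n=\kappa^{-1}F^{-T}N .
\end{equation}
Let $H(\theta)$ be smooth and $1$-periodic. Let $A(t,y)$ and $\rho(t,y,\theta)$ be smooth, with $\rho$ periodic in $\theta$, and both supported for $(t,y)$ in a compact subset of $[0,\infty)\times U$. Define
\begin{equation}\label{3.5}
\begin{gathered}
\alpha=AH''(\theta),\qquad \sigma=\kappa^2\alpha,\\
T=-\bigl(\kappa^2\p_t\alpha+\sigma(b\cdot n)^2\bigr)(\tau\otimes n+n\otimes\tau).
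\end{gathered}
\end{equation}

\begin{lem}\label{lem2}
For every large $\mu$ there is a relaxed solution $(X_\mu,S_\mu)$, with the same energy $\mathcal E(t)$ as $(X,S)$, such that with $\theta=\mu N\cdot y$,
\begin{equation}\label{3.6}
\begin{aligned}
X_\mu&=X+o(1),\\
b_\mu&=b+\sigma(b\cdot n)\tau+o(1),\\
L_\mu&=L+\kappa^2\p_t\alpha\;\tau\otimes n+o(1),\\
S_\mu&=S-\langle\sigma^2\rangle(b\cdot n)^2\,\tau\otimes\tau+T+(\rho-\langle\rho\rangle)I+o(1).
\end{aligned}
\end{equation}
Here $o(1)$ tends to zero uniformly as $\mu\to\infty$, together with each of its time derivatives. Also $X_\mu^{-1}\to X^{-1}$ uniformly, and $X_\mu=X$ outside the support of $AH(\mu N\cdot y)$. Near a given time, $(X_\mu,S_\mu)$ depends only on the data near that time, and it equals $(X,S)$ if $A$ and $\rho$ vanish there.
\end{lem}

The proof is given in Appendix \ref{appA}.

\section{The iteration step}\label{sect4}

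\begin{prop}\label{p1}
Let $K\geq K_*(p)$ and $\eta>0$, and let $(X,S,\La)$ be $K$-admissible. Put $K'=\Ga^3K$. Then there is a $K'$-admissible triple $(X',S',\La')$ with $\mathcal E'=\mathcal E$ and $\La'\geq\Ga^2\La$, such that $X'$, $(X')^{-1}$ and $u'$ are uniformly $\eta$-close to $X$, $X^{-1}$ and $u$. For $s\in\{2,p\}$ and every $t\geq0$,
\begin{gather}
\int m'(\La')^s\,dy\leq\frac1K\int m\La^s\,dy,\qquad \int m'|b'|^s\,dy\leq\frac1K\int m|b|^s\,dy,\label{4.1}\\
\|\na u'-\na u\|_{L^s}^s\leq\ga^2\int m\La^s\,dy,\qquad \|B'-B\|_{L^s}^s\leq\ga^2\int m|b|^s\,dy.\label{4.2}
\end{gather}
If the members of a family of triples coincide on $[0,t_*]$, the new triples can be chosen to coincide on $[0,t_*-1/(8\lambda(t_*))]$.
\end{prop}

In this statement and in its proof, a prime on $X,S,\La,\mathcal E$ and the associated quantities refers to the new triple. The proof fills this section. Implicit constants depend only on $p$, so that any positive power of $\Ga$ absorbs them once $K_*$ is large.

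\subsection{Localization}\label{sub4.1}
Let $c>0$ be a small absolute constant. We first divide time into slabs by setting
\[
T_0=0,\qquad T_{h+1}=T_h+c/\lambda(T_h).
\]
Then $T_h\to\infty$. Let $\hat\chi_h$ be the associated partition \eqref{3.3}, and put $T_{-1}=0$.

For each $h$, choose a small $d_h>0$ and a smooth partition $\sum_\nu\varphi_\nu(y)^2=1$ with $\varphi_\nu\geq0$. We take $\varphi_\nu$ supported in the disc $D(y_\nu,d_h)$, where the $y_\nu$ form a grid of mesh comparable to $d_h$. For each pair $(h,\nu)$, set
\[
t_0=T_{h-1},\qquad t_{l+1}=t_l+c/\La(t_l,y_\nu),
\]
and let $\chi_l$ be the associated partition. We use the indices $i=(h,\nu,l)$ for which
\[
w_i=\hat\chi_h(t)\,\chi_l(t)\,\varphi_\nu(y)
\]
is not identically zero. The $w_i$ are flat, and $\sum_iw_i^2=1$.

Let $\La_i,r_i,m_i,b_i,F_i$ be the values of $\La,r,m,b,F$ at $(t_l,y_\nu)$. The function $w_i$ is supported in the first of the closed boxes
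\begin{align*}
Q_i&=\{t\geq0:\ |t-t_l|\leq2c/\La_i\}\times\overline D(y_\nu,d_h),\\
Q_i^*&=\{t\geq0:\ |t-t_l|\leq4c/\La_i\}\times\overline D(y_\nu,3d_h).
\end{align*}
Recall \eqref{2.6} and the identities $\p_tF=LF$ and $\p_tb=Lb$. If $c$ is a small enough absolute constant, and $d_h$ is then chosen by uniform continuity near the $h$-th slab, we have on $Q_i^*$
\begin{equation}\label{4.3}
\Bigl|\frac\La{\La_i}-1\Bigr|+\Bigl|\frac r{r_i}-1\Bigr|+\frac{|b-b_i|}{|b_i|}+|FF_i^{-1}-I|\leq c_0 .
\end{equation}
Each point lies in boundedly many boxes $Q_i^*$. Indeed, it is close to boundedly many slabs, and for each of these it involves boundedly many $\nu$ and $l$. Each bounded time interval meets only finitely many boxes.

The term $T$ in \eqref{3.5} costs one time derivative. To recover it we mollify $S$. Fix a smooth kernel supported in $[0,1]$, with integral $1$ and vanishing moments of orders $1,\dots,k-1$. Let $S_i$ be the forward average of $S$ in $t$ against this kernel, at the scale $1/(\Ga\La_i)$. By Taylor's formula and \eqref{2.6}, on $Q_i$,
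\begin{equation}\label{4.4}
\begin{aligned}
|\p_t^j(S-S_i)|&\lesssim\Ga^{-k}r\,(\Ga\La)^j&&(0\leq j\leq k),\\
|\p_t^jS_i|&\lesssim r\,(\Ga\La)^j&&(0\leq j\leq k+1).
\end{aligned}
\end{equation}

\subsection{Construction of the shears}\label{sub4.2}
Each box carries three shears, indexed by $\io=(i,j)$ with $j=1,2,3$. We enumerate all the $\io$ in a sequence, in order of increasing $h$.

\smallskip
\emph{Directions.} Apply Lemma \ref{lem1} with the direction $b_i$, and define $N_\io$ by $F_iN_\io^\perp=\tau_j^0$. Let $\kappa_\io,\tau_\io,n_\io$ be given by \eqref{3.4}. By \eqref{4.3}, on $Q_i^*$ we have
\begin{equation}\label{4.5}
\kappa_\io\sim1,\qquad |\tau_\io-\tau_j^0|\leq4c_0,\qquad |b\cdot n_\io|\geq|b|/3 .
\end{equation}
The time derivatives of order $j'\leq k+1$ of $\kappa_\io$, $\tau_\io$, $n_\io$ and $b/|b_i|$ are $O(\La^{j'})$.

\smallskip
\emph{Profiles.} Set $f_i=m_i/\ga^2$. By \eqref{2.7}, $f_i\leq K/\ga\leq K^{-2}$. Fix $H_0\in C_c^\infty(-1,1)$ with $\int(H_0'')^2=1$, and let $H_\io$ be the $1$-periodic extension of $f_i^2H_0(\theta/f_i)$. Then
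\[
|H_\io''|\lesssim1,\qquad \langle(H_\io'')^2\rangle=f_i .
\]
Choose cutoffs $\zeta_\io$ and $\tilde\zeta_\io$ with values in $[0,1]$, each a product of a function of $t$, a function of $y$ and a periodic function of $\theta$, such that
\begin{itemize}
\item $\zeta_\io=1$ near $Q_i\times[-f_i,f_i]$, and $\tilde\zeta_\io=1$ on the support of $\zeta_\io$;
\item $\tilde\zeta_\io$ is supported in $Q_i^*\times[-3f_i,3f_i]$, with $\theta$ taken modulo $1$;
\item $1-\zeta_\io$ and $\tilde\zeta_\io$ are flat.
\end{itemize}

\smallskip
\emph{The isotropic part of the new stress.} Define
\begin{equation}\label{4.6}
\rho_\io=\ga\Ga^2K|b_i|^2\,\tilde\zeta_\io,\qquad \beta_0=\Ga^{1-k}\sum_iw_i^2r_i,\qquad \beta=\beta_0+\sum_\io\langle\rho_\io\rangle .
\end{equation}
Then $\beta_0\sim\Ga^{1-k}r$. Also $\ga\Ga^2K|b_i|^2f_i=r_i\Ga^2K/\ga\leq r_i/\Ga$. Therefore
\begin{equation}\label{4.7}
|\p_t^j\beta|\lesssim\Ga^{-1}r\La^j,\qquad 0\leq j\leq k+1 .
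\end{equation}

\smallskip
\emph{Amplitudes.} By \eqref{2.5}, \eqref{4.3}, \eqref{4.4} and \eqref{4.7}, Lemma \ref{lem1} applies on $Q_i$ to $G=(S_i-\beta I)/r_i$. It gives
\begin{equation}\label{4.8}
S_i-\beta I=r_i\sum_{j=1}^3a_{(i,j)}^2\,\tau_{(i,j)}\otimes\tau_{(i,j)},\qquad \frac12\leq a_\io\leq1,
\end{equation}
and $|\p_t^ja_\io|\lesssim(\Ga\La)^j$ for $j\leq k+1$.

We now choose the frequencies $\mu_\io$ one after another. When those of the earlier indices $\io'<\io$ have been fixed, put
\begin{equation}\label{4.9}
\begin{gathered}
\psi_\io(t,y)=\prod_{\io'<\io}\bigl(1-\zeta_{\io'}(t,y,\mu_{\io'}N_{\io'}\cdot y)\bigr),\\
A_\io=\ga\,w_i\,\psi_\io\,\frac{a_\io|b_i|}{\kappa_\io^2\,|b\cdot n_\io|}.
\end{gathered}
\end{equation}
The function $\psi_\io$ is flat and vanishes near the supports of all earlier shears. Apply Lemma \ref{lem2} to the current relaxed solution, with $N_\io,H_\io,A_\io,\rho_\io$ and a large $\mu_\io$. Near the support of $A_\io$, the current flow map is still the original $X$. Hence the terms $\alpha_\io,\sigma_\io,T_\io$ of \eqref{3.5} are computed from the original $F$ and $b$. The choice \eqref{4.9} gives
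\begin{equation}\label{4.10}
\langle\sigma_\io^2\rangle(b\cdot n_\io)^2=w_i^2\psi_\io^2\,r_ia_\io^2 .
\end{equation}
Only finitely many shears act on each bounded time interval. The process therefore defines a smooth relaxed solution $(X',S')$ with $\mathcal E'=\mathcal E$.

From now on, functions with the index $\io$ are evaluated at $\theta=\mu_\io N_\io\cdot y$. At each point, at most one $\sigma_\io$ is nonzero. We impose two requirements on the $\mu_\io$.

First, the set $\{|\theta|\leq3f_i\bmod1\}$ should fill at most the fraction $7f_i$ of the disc $D(y_\nu,3d_h)$. This holds for large $\mu_\io$.

Second, the $o(1)$ terms in \eqref{3.6} should be negligible. By taking $\mu_\io$ large, we can make their sum, together with its first $k$ time derivatives, smaller than any prescribed positive continuous function of $t$. Below they are only compared with positive continuous quantities, such as $\beta_0\La^j$, that were fixed before any $\mu_\io$ was chosen. We denote them by $o$ and absorb them without further comment. The same choice makes $X'$, $(X')^{-1}$ and $u'$ as close to $X$, $X^{-1}$ and $u$ as we wish.

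Summing \eqref{3.6} over $\io$ and using \eqref{4.6}, \eqref{4.8} and \eqref{4.10}, we obtain
\begin{align}
b'&=b+\sum_\io\sigma_\io(b\cdot n_\io)\tau_\io+o,\label{4.11}\\
L'&=L+\sum_\io\kappa_\io^2\,\p_t\alpha_\io\;\tau_\io\otimes n_\io+o,\label{4.12}\\
S'&=\rho_*I+\sum_iw_i^2(S-S_i)+\sum_\io(T_\io+R_\io)+o,\label{4.13}
\end{align}
where
\[
\rho_*=\beta_0+\sum_\io\rho_\io,\qquad R_\io=w_i^2(1-\psi_\io^2)\,r_ia_\io^2\,\tau_\io\otimes\tau_\io .
\]
The term $R_\io$ is the part of the stress left where the strips of $\io$ are cut by earlier strips. Finally, we define
\begin{equation}\label{4.14}
g=\Bigl(1+\sum_\io\sigma_\io^2\Bigr)^{1/2},\qquad \La'=\Ga^2g\La .
\end{equation}

\subsection{Admissibility of the new triple}
We begin with the shears. By \eqref{4.5} and \eqref{4.9},
\[
|\alpha_\io|\sim|\sigma_\io|\sim\ga\,w_i\psi_\io|H_\io''|.
\]
Since $w_i\psi_\io$ is flat, for $0\leq j\leq k+1$,
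\begin{equation}\label{4.15}
\begin{aligned}
|\p_t^j\alpha_\io|+|\p_t^j\sigma_\io|&\lesssim\ga|H_\io''|(w_i\psi_\io)^{1-\e_1}(\Ga\La)^j\\
&\lesssim\min\bigl(\ga,\ \Ga^{1/2}g\bigr)(\Ga\La)^j .
\end{aligned}
\end{equation}
For the second bound in the minimum, we estimated the first line by $\ga^{\e_1}|\sigma_\io|^{1-\e_1}(\Ga\La)^j$ and used \eqref{3.1}.

It follows that $|\p_tg|\lesssim\Ga^{3/2}g\La$, so that $|\p_t\La'|\leq(\La')^2$. By \eqref{4.12} and \eqref{4.15}, for $0\leq j\leq k$,
\[
|\p_t^jL'|\lesssim\Ga^{1/2}g(\Ga\La)^{j+1},\qquad\text{hence}\qquad |\p_t^jL'|\leq(\La')^{j+1}.
\]
Since $|b\cdot n_\io|\geq|b|/3$, formula \eqref{4.11} also gives
\begin{equation}\label{4.16}
|b'|\sim g|b|,\qquad 1\leq g\lesssim\ga .
\end{equation}

We turn to the stress. By \eqref{4.15} and \eqref{2.7}, for $0\leq j\leq k$,
\[
|\p_t^jT_\io|+|\p_t^jR_\io|\lesssim\bigl(\ga\Ga\La+\ga|b|^2+r\bigr)(\Ga\La)^j\lesssim\ga\Ga K|b|^2(\Ga\La)^j .
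\]
On the support of $T_\io$ we have $\tilde\zeta_\io=1$. On the support of $R_\io$ we have $\tilde\zeta_{\io'}=1$ for some $\io'<\io$. In both cases $\rho_*\gtrsim\ga\Ga^2K|b|^2$. The sum over $i$ in \eqref{4.13} is compared with $\beta_0$ by means of \eqref{4.4}. Altogether,
\begin{equation}\label{4.17}
|\p_t^j(S'-\rho_*I)|\lesssim\Ga^{-1}\rho_*(\Ga\La)^j,\qquad 0\leq j\leq k .
\end{equation}
In particular $r'\sim\rho_*$, and \eqref{2.5} holds for $S'$.

It remains to differentiate $\rho_*$. Clearly $|\p_t^j\beta_0|\lesssim\La^j\beta_0$. By the lower bound on $m$ in \eqref{2.7},
\[
\ga\Ga^2K|b_i|^2\lesssim\ga\Ga^{k+1}K^{k+1}\beta_0\qquad\text{on }Q_i^*.
\]
The flatness of $\tilde\zeta_\io$ and \eqref{3.1} then give
\[
|\p_t^j\rho_\io|\lesssim\La^j\bigl(\ga\Ga^2K|b_i|^2\bigr)^{\e_1}\rho_\io^{1-\e_1}\lesssim\Ga^{1/2}\La^j\rho_* .
\]
With \eqref{4.17}, this shows that $|\p_t^jS'|\lesssim(\Ga\La)^jr'$ for $1\leq j\leq k$. Thus \eqref{2.6} holds for the new triple.

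Let $Z(t,y)$ be the number of indices $\io$ for which $(t,y,\mu_\io N_\io\cdot y)$ lies in the support of $\tilde\zeta_\io$. Then $Z\lesssim1$, and $g=1$ where $Z=0$. By \eqref{4.16} and $r'\sim\rho_*$,
\begin{equation}\label{4.18}
m'\sim\frac{\rho_*}{g^2|b|^2}\lesssim g^{-2}\bigl(\Ga^{1-k}m+\ga\Ga^2KZ\bigr).
\end{equation}
We can now check \eqref{2.7} with $K'=\Ga^3K$ and $\ga'=(K')^\ell$. For the upper bounds,
\[
\La'/|b'|^2\lesssim\Ga^2K,\qquad m'\lesssim\ga\Ga^2K,
\]
so that $\La'\leq K'|b'|^2$ and $m'\leq K'\ga'$. For the lower bound there are two cases. Where $g=1$, we have $m'\gtrsim\Ga^{1-k}K^{-k}$. Where $g>1$, some $\tilde\zeta_\io$ equals $1$, and $m'\gtrsim\Ga^2K/\ga\geq K^{-\ell}$. In both cases $m'\geq(K')^{-k}$. Hence $(X',S',\La')$ is $K'$-admissible.

\subsection{The integral estimates}
Let $\omega$ stand for either $\La$ or $|b|$, and let $s\in\{2,p\}$. On $Q_i^*$, the functions $m$ and $\omega$ are comparable to constants. The strips of the box fill at most the fraction $7m_i/\ga^2$ of its disc, and the boxes have bounded overlap. Therefore, at each time,
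\begin{equation}\label{4.19}
\int Z\omega^s\,dy\lesssim\ga^{-2}\int m\omega^s\,dy .
\end{equation}
By \eqref{4.14} and \eqref{4.16}, $\omega'\lesssim\Ga^2g\omega$. We combine this with \eqref{4.18}, using $2\leq s<3$ and, where $Z\geq1$, the bounds $g\lesssim\ga$ and $m\leq K\ga$. The result is
\[
m'(\omega')^s\lesssim\Ga^{7-k}m\omega^s+\Ga^8K\ga^{s-1}Z\omega^s .
\]
After integration, \eqref{4.19} yields
\begin{equation}\label{4.20}
\int m'(\omega')^s\,dy\lesssim\bigl(\Ga^{7-k}+\Ga^8K\ga^{p-3}\bigr)\int m\omega^s\,dy .
\end{equation}
By \eqref{2.3}, $\Ga^{7-k}\leq\Ga^{-1}K^{-1}$ and $\Ga^8K\ga^{p-3}=K^{8\e-2}$. This proves \eqref{4.1}. It is here that $p<3$ is needed.

Next, \eqref{4.11}, \eqref{4.12} and \eqref{4.15} give
\[
|L'-L|\lesssim\ga\Ga\La Z+|o|,\qquad |b'-b|\lesssim\ga|b|Z+|o|.
\]
By \eqref{4.19}, the integrals of the $s$-th powers of these differences are bounded by $C\Ga^3\ga\int m\omega^s\,dy$, with the corresponding $\omega$. Since $X'$ preserves area,
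\[
\|\na u'-\na u\|_{L^s}\leq\|L'-L\|_{L^s}+\|(\na u)\circ X-(\na u)\circ X'\|_{L^\infty}.
\]
The last term is as small as we wish, because $u$ is smooth. The same argument applies to $B$. As $\Ga^4\leq\ga$, we obtain \eqref{4.2}.

\subsection{Dependence on the data}
Consider the choices attached to the slab $h$, namely $d_h$ and the frequencies of its shears. The requirements on them involve only earlier choices and the data at times $t\leq T_h+Cc/\lambda(T_h)$, where $C$ is an absolute constant. This includes the choices of the few neighbouring slabs which enter $\beta$. The shears of the slab $h$ change nothing before the time $T_h-Cc/\lambda(T_h)$.

Suppose that the members of a family coincide on $[0,t_*]$. Perform the construction for one of them. For the others, copy all the choices whose requirements involve only times in $[0,t_*]$, and make the remaining choices separately. Since $1/\lambda$ is $1$-Lipschitz, the results coincide up to the time $t_*-C'c/\lambda(t_*)$, with $C'$ absolute. We take $c\leq1/(8C')$. The proof of Proposition \ref{p1} is complete. \qed

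\section{The proof of Theorem \ref{T}}\label{sect5}

Start from the given triple and $K_0=K$. Apply Proposition \ref{p1} repeatedly, with $2^{-j-1}\eta$ in place of $\eta$ at the $j$-th step. We get $K_j$-admissible triples $(X_j,S_j,\La_j)$, all with the energy $\mathcal E(t)$, where $K_{j+1}=K_j^{1+3\e}$. Let $\ga_j=K_j^\ell$. For $\omega\in\{\La,|b|\}$ and $s\in\{2,p\}$, put
\[
D_j(t)=\ga_j^2\int m_j\omega_j^s\,dy .
\]
Since $\ga_{j+1}^2/\ga_j^2=K_j^{6\e\ell}=K_j^{1/2}$, the estimate \eqref{4.1} gives
\begin{equation}\label{5.1}
D_{j+1}(t)\leq K_j^{-1/2}D_j(t)\leq\frac18D_j(t).
\end{equation}
By \eqref{4.2} and \eqref{5.1}, the sequences $\na u_j$ and $B_j$ converge in $L^p$, locally uniformly in time. The sequence $u_j$ converges uniformly. The limit $(u,B)$ satisfies $\|u-\bar u\|_{L^\infty}\leq\eta$, and \eqref{2.8} follows by summing a geometric series.

Take $\omega=|b|$ and $s=2$ in \eqref{5.1}. Since $m_j|b_j|^2=r_j$ and $|S_j|\leq2r_j$, we see that $S_j\to0$ in $L^1$, locally uniformly in time. The fields $(u_j,B_j)$ solve \eqref{1.2} with the additional force $\dv(S_j\circ X_j^{-1})$, and they converge strongly in $L^2$. Thus $(u,B)$ is a weak solution, and $E(t)=\mathcal E(t)$ for every $t$.

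The maps $X_j$ and $X_j^{-1}$ converge uniformly. Their limits $X_\infty$ and $X_\infty^{-1}$ are therefore mutually inverse area preserving homeomorphisms. Passing to the limit in $\p_tX_j=u_j(t,X_j)$ gives $\p_tX_\infty=u(t,X_\infty)$. If $\phi_0$ is a potential of $b_0$, then $\phi_0\circ X_j^{-1}$ is a potential of $B_j$, and this relation also passes to the limit.

Finally, consider a family of triples which coincide on $[0,t_*]$. After $j$ steps they coincide on $[0,t_*^j]$, where
\[
t_*^0=t_*,\qquad t_*^{j+1}=t_*^j-\frac1{8\lambda_j(t_*^j)},\qquad \lambda_j\geq2^j\lambda .
\]
As long as $t_*-t_*^j\leq1/(2\lambda(t_*))$, the Lipschitz property gives $1/\lambda(t_*^j)\leq3/(2\lambda(t_*))$. By induction, the total loss is at most $3/(8\lambda(t_*))$. This proves Theorem \ref{T}. \qed

\section{The proof of Theorem \ref{th1} and Theorem \ref{th2}}\label{sect6}

\begin{proof}[Proof of Theorem \ref{th1}]
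For $a\in[0,1]$ and $z\geq0$, let
\[
\varrho_a(z)=\frac32+c_1\Bigl(\frac1{1+z}-a\,\vartheta(z-3)\Bigr).
\]
If $c_1=c_1(p)>0$ is small, then
\begin{equation}\label{6.1}
\begin{gathered}
1\leq\varrho_a\leq2,\qquad \varrho_a'(z)\leq-\frac{c_1}{(1+z)^2},\\
|\varrho_a^{(j)}(z)|\leq\frac1{(1+z)^j}\quad(1\leq j\leq k).
\end{gathered}
\end{equation}
Let $K\geq K_*$ and $t_1=K\ga^2$. We take $b_0=e_1$ and
\[
X(t,y)=y,\qquad S=K^{1-k}\varrho_a(t/t_1)\,I,\qquad \La=\frac1{t+t_1}.
\]
This is a relaxed solution with $L=0$, $b=e_1$ and $m=r=K^{1-k}\varrho_a(t/t_1)$. By \eqref{6.1}, the triple is $K$-admissible. Theorem \ref{T} provides weak solutions $(u^a,B^a)$ which satisfy (i) and (iii), have $\|u^a\|_{L^\infty}\leq\delta/2$, and have the energies
\[
E^a(t)=\frac12+K^{1-k}\varrho_a(t/t_1).
\]
From \eqref{2.8} with $s=2$ and from \eqref{6.1}, we get
\[
\|\na u^a(t)\|_{L^2}^2\lesssim\ga^2K^{1-k}\La^2,\qquad -\frac{d}{dt}E^a(t)\geq c_1K^{1-k}t_1\La^2 .
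\]
The quotient of the two quantities is $O(1/K)$. Hence \eqref{1.4} holds for large $K$. Since $\delta<1$, each $(u^a,B^a)$ is a Leray--Hopf solution. From \eqref{2.8} with $s=p$,
\[
\|\na u^a(t)\|_{L^p}^p+\|B^a(t)-e_1\|_{L^p}^p\lesssim K^{2\ell+1-k}.
\]
The exponent is negative by \eqref{2.3}. So the required smallness holds for large $K$, in fact at all times.

The triples coincide on $[0,3t_1]$, and $1/(2\lambda(3t_1))=2t_1$. By the last assertion of Theorem \ref{T}, the solutions can be chosen to coincide on $[0,t_1]$. In particular they have the same initial data. They are pairwise distinct, since their energies differ for $t\geq4t_1$.
\end{proof}

\begin{rmk}
Any two of these solutions agree up to a last time. Taking their common value at that time as the initial datum gives two Leray--Hopf solutions which differ on every interval $[0,t]$, $t>0$.
\end{rmk}

\begin{proof}[Proof of Theorem \ref{th2}]
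Extend $\bar u$ to a smooth divergence free field with zero mean on $[0,\infty)$, vanishing for $t\geq T+1$. Let $X$ be its flow and let $b_0=\bar B(0)$. The field defined by \eqref{2.1} extends $\bar B$. With $\mathbb P$ the Leray projector, set
\[
R=\mathcal R\,\mathbb P\bigl(\p_t\bar u+\dv(\bar u\otimes\bar u-\bar B\otimes\bar B)-\Delta\bar u\bigr),\qquad C_*=c_0^{-1}\sup_{[0,T]\times\T^2}|R| .
\]
Then $C_*=0$ if $(\bar u,\bar B)$ solves \eqref{1.2} on $[0,T]$. Extend $e-\bar E$ to a smooth function $r(t)$ on $[0,\infty)$ which is constant for large $t$ and satisfies $r(t)>c_0^{-1}\|R(t)\|_{L^\infty}$. Put $S=rI+R\circ X$.

The pair $(X,S)$ is a relaxed solution, it satisfies \eqref{2.5}, and $\mathcal E=e$ on $[0,T]$. All quantities are independent of time for large $t$, and $r$ and $|b|$ are bounded above and away from zero. Hence \eqref{2.6} holds with a large constant $\La$, and then \eqref{2.7} holds with a large $K$. Theorem \ref{T} gives the desired solution.
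\end{proof}

\appendix

\section{The proof of Lemma \ref{lem2}}\label{appA}

We denote by $\mathcal O$ any function of the form $\mu^{-1}G(t,y,\mu N\cdot y,\mu^{-1})$. Here $G$ is smooth up to $\mu^{-1}=0$, periodic in its third argument, and compactly supported in $(t,y)\in[0,\infty)\times U$. Such a function is $o(1)$, and its $y$-gradient is bounded uniformly in $\mu$, together with all time derivatives.

\smallskip
\emph{Step 1. The flow map.} For each $t$, let $Y_\mu(t,\cdot)$ be the time one map of the Hamiltonian vector field $\na^\perp\bigl(\mu^{-2}A(t,y)H(\mu N\cdot y)\bigr)$. It preserves area and fixes the points outside the support of the Hamiltonian. Write the trajectory from $y$ as $y+\mu^{-1}z(\varsigma)$, $0\leq\varsigma\leq1$, and put $\theta=\mu N\cdot y$. Then $z(0)=0$ and
\[
\frac{dz}{d\varsigma}=A(t,y+\mu^{-1}z)H'(\theta+N\cdot z)N^\perp+\mu^{-1}H(\theta+N\cdot z)\na^\perp A(t,y+\mu^{-1}z).
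\]
The solution is smooth in $(t,y,\theta,\mu^{-1})$ and periodic in $\theta$. At $\mu^{-1}=0$ it equals $\varsigma AH'(\theta)N^\perp$. Consequently
\[
Y_\mu=y+\mathcal O,\qquad \na Y_\mu=I+\alpha N^\perp\otimes N+\mathcal O .
\]
Set $X_\mu(t,y)=X(t,Y_\mu(t,y))$. Then $X_\mu=X+\mathcal O$, $X_\mu^{-1}\to X^{-1}$ uniformly, and
\begin{equation}\label{A.1}
\begin{aligned}
F_\mu&=F+\alpha\,FN^\perp\otimes N+\mathcal O,\\
F_\mu^{-T}&=F^{-T}-\alpha\,F^{-T}N\otimes N^\perp+\mathcal O .
\end{aligned}
\end{equation}
Since $N\cdot b_0=\kappa\,b\cdot n$, we get $b_\mu=b+\sigma(b\cdot n)\tau+\mathcal O$. Differentiating the first line of \eqref{A.1} gives
\[
\p_tF_\mu=LF_\mu+\p_t\alpha\,FN^\perp\otimes N+\mathcal O .
\]
As $F_\mu^{-T}N=\kappa n+\mathcal O$, it follows that $L_\mu=L+\kappa^2\p_t\alpha\,\tau\otimes n+\mathcal O$.

\smallskip
\emph{Step 2. The residual force.} Let $S_\mu^0$ be the right-hand side of the last line of \eqref{3.6}, without the term $o(1)$. Let $q_\mu=q+\rho-\langle\rho\rangle$, and form $\Sigma_\mu$ from $L_\mu,b_\mu,S_\mu^0,q_\mu$ as in \eqref{2.2}. The term $T$ cancels all multiples of $\tau\otimes n+n\otimes\tau$. What remains is
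\[
\Sigma_\mu=\Sigma+\xi\,\tau\otimes\tau+\mathcal O,\qquad \xi=2\sigma(b\cdot n)(b\cdot\tau)+\bigl(\sigma^2-\langle\sigma^2\rangle\bigr)(b\cdot n)^2 .
\]
Note that $\langle\xi\rangle=\langle\alpha\rangle=0$. Using \eqref{A.1}, $F^{-1}\tau=\kappa^{-1}N^\perp$ and $\tau\cdot F^{-T}N=0$, we find
\[
\Sigma_\mu F_\mu^{-T}=\Sigma F^{-T}+V\otimes N^\perp+\mathcal O,\qquad V=\kappa^{-1}\xi\,\tau-\alpha\,\Sigma F^{-T}N,
\]
with $\langle V\rangle=0$. Hence
\[
f_\mu:=\p_t^2X_\mu-\dv_y(\Sigma_\mu F_\mu^{-T})=\mathcal O-\dv_y\bigl(V\otimes N^\perp+\mathcal O\bigr).
\]
The derivative $N^\perp\cdot\na_y$ does not act on the phase. So each $\p_t^jf_\mu$ is bounded uniformly in $\mu$. Since $\langle V\rangle=0$, integration by parts shows that $\p_t^jf_\mu$ tends to zero when tested against a smooth function of $y$. By boundedness, the convergence is uniform in $t$ and over any compact subset of $L^1(\T^2)$ of test functions.

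Moreover, $f_\mu$ has zero mean. Indeed, $u_\mu-u$ is divergence free and compactly supported in the topological disc $X(t,U)$, so its mean vanishes. Therefore $\int\p_t^2X_\mu\,dy=\int\p_t^2X\,dy=0$.

\smallskip
\emph{Step 3. The corrector.} Put $S_\mu^1=\bigl(\mathcal R(f_\mu\circ X_\mu^{-1})\bigr)\circ X_\mu$. Then $(X_\mu,S_\mu^0+S_\mu^1)$ is a relaxed solution. The operator $\mathcal R$ is a convolution with a kernel $\mathcal K$ which is smooth away from the origin and satisfies $|\na^j\mathcal K(x)|\leq C_j|x|^{-1-j}$. Thus
\[
S_\mu^1(t,y)=\int_{\T^2}\mathcal K\bigl(X_\mu(t,y)-X_\mu(t,y')\bigr)f_\mu(t,y')\,dy' .
\]
By Step 1, the maps $X_\mu$ are bi-Lipschitz and their time derivatives are Lipschitz, uniformly in $\mu$. Each time derivative of the kernel in this integral is therefore bounded by $C/|y-y'|$. Away from the diagonal, it converges uniformly to the corresponding expression for $X$. So it converges in $L^1(dy')$, uniformly in $(t,y)$. The limits form a compact subset of $L^1$ as $(t,y)$ ranges over a compact set. Step 2 now shows that $S_\mu^1=o(1)$.

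\smallskip
\emph{Step 4. The energy.} The change in $|\p_tX|^2+|b|^2+\tr S$ equals $\xi+2(\rho-\langle\rho\rangle)+o(1)$. Its leading part has zero mean in $\theta$, so the change in $\mathcal E(t)$ is $o(1)$. We restore the original energy by setting
\[
S_\mu=S_\mu^0+S_\mu^1+c_\mu(t)I
\]
with a suitable $c_\mu=o(1)$. This does not affect \eqref{2.2}, since $\dv_yF_\mu^{-T}=0$. All the operations above are local in time, and they change nothing near a time at which $A$ and $\rho$ vanish. The lemma is proved. \qed

\section{The proof of Theorem \ref{th3}}\label{appB}

Let the subscript $\epsilon$ denote mollification in $x$, and put
\[
\mathcal C_\epsilon=\bigl(\dv(B\otimes u)\bigr)_\epsilon-u\cdot\na B_\epsilon .
\]
The mollified equations give
\begin{multline*}
\frac12\frac d{dt}\bigl(\|u_\epsilon\|_{L^2}^2+\|B_\epsilon\|_{L^2}^2\bigr)+\|\na u_\epsilon\|_{L^2}^2\\
=\int(u\otimes u-B\otimes B)_\epsilon:\na u_\epsilon\,dx+\int(B\cdot\na u)_\epsilon\cdot B_\epsilon\,dx-\int\mathcal C_\epsilon\cdot B_\epsilon\,dx .
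\end{multline*}
We have $u\in L^4_{t,x}$ by Ladyzhenskaya's inequality, and $\na u,B\in L^3_{t,x}$ by assumption. So the sum of the first two integrals converges in $L^1(0,T)$ to
\[
\int\bigl(u\otimes u:\na u-B\otimes B:\na u+(B\cdot\na u)\cdot B\bigr)\,dx=0 .
\]
The commutator lemma \cite[Lemma II.1]{DPL} states that, for $u\in W^{1,3}$ and $B\in L^3$,
\[
\|\mathcal C_\epsilon\|_{L^{3/2}}\leq C\|\na u\|_{L^3}\|B\|_{L^3}\qquad\text{and}\qquad \mathcal C_\epsilon\to0\ \text{ in }L^{3/2}.
\]
By dominated convergence, the third integral tends to zero in $L^1(0,T)$. Integrating in time and letting $\epsilon\to0$ gives \eqref{1.3}. \qed

\end{document}
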